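\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Card}{\operatorname{Card}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}

\title{Linear independence of odd zeta values\\ in prescribed intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

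\begin{document}

\maketitle

\begin{abstract}
We show that linearly independent odd zeta values can be found at prescribed places. Given disjoint blocks of at least $76\sqrt{s\log s}$ consecutive odd integers between $3$ and $s$, one can pick an integer $k$ in every block so that $1$ and the numbers $\zeta(k)$ are linearly independent over the rationals. Longer blocks contribute more values, and there is a version with infinitely many intervals. With a single block, the method shows that $1,\zeta(3),\zeta(5),\ldots,\zeta(s)$ span a space of dimension at least $\frac12(s/\log s)^{2/3}$ for large odd $s$, whereas Fischler's bound is $0.21\sqrt{s/\log s}$.

The proof rests on an interpolation determinant built from dilated Hurwitz zeta functions. It gives a lower bound for the dimension attached to a union of blocks, to which we apply Rado's theorem on independent transversals.
\end{abstract}

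\bigskip

\noindent Math. Subject Classification: 11J72 (Primary), 11M06 (Secondary).

\section{Introduction}

By Euler's formula, the value of $\zeta(k)=\sum_{n\geq1}n^{-k}$ at an even integer $k\geq2$ is a rational multiple of $\pi^k$. The values at odd integers are far less understood. For a finite set $\calS$ of odd integers $k\geq3$, let
$$
d(\calS)=\dim_\Q\Span_\Q\big(\{1\}\cup\{\zeta(k),\ k\in\calS\}\big).
$$
The conjecture is that $d(\calS)=1+\Card\calS$ for every $\calS$.\footnote{The preprint~\cite{Joint} takes as an input an algebraic independence statement on Dirichlet $L$-values which contains this conjecture. We have not seen a proof of that statement, and we do not use it.} Ap\'ery~\cite{Apery} proved this for $\calS=\{3\}$, and Fauzan~\cite{Fauzan} did so very recently for $\calS=\{5\}$ (see also~\cite{Davidson}).

For $\calS=\{3,5,\ldots,s\}$ with $s$ large, Ball and Rivoal~\cite{BR,Rivoal} obtained a lower bound of order $\log s$, in which Lai~\cite{Lai} later improved the constant. Fischler~\cite{Fischler} replaced it with
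\begin{equation}\label{eqFischler}
d(\{3,5,\ldots,s\})\geq0.21\sqrt{\frac{s}{\log s}} .
\end{equation}
If one only counts irrational values, a bound $2.78\sqrt{s\log\log s/\log s}$ is available. It is due to Fischler, Lai, Sprang and Zudilin~\cite{FLSZ}, after~\cite{FSZ} and~\cite{LaiYu}.

Less is known about the location of these values. Zudilin~\cite{Zudilin} showed that for every odd $x\geq1$, one of $\zeta(x+2),\zeta(x+4),\ldots,\zeta(8x-1)$ is irrational. Fischler~\cite{Distribution} found $\frac{1-\eps}{1+\log2}\log(s/x)$ independent values with well-spaced arguments in $[x,s]$, when $s/x$ is large. Both results need intervals at least as long as their distance to the origin.

\bigskip

Our main result strengthens~\eqref{eqFischler} by prescribing where the independent values lie. We call \emph{block} a non-empty finite set of consecutive odd integers.

\begin{Th}\label{thblocks}
Let $s\geq3$ be an integer, and let $\calB_1,\ldots,\calB_m\subset[3,s]$ be pairwise disjoint blocks, each with $L$ elements. Let $w$ be a positive integer such that
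$$
w\leq\frac1{400}\min\left(\frac{L^2}{s\log s},\ \frac{L}{(ms\log^2s)^{1/3}}\right).
$$
Then one can choose $w$ integers $k$ in each block in such a way that $1$ and the $mw$ numbers $\zeta(k)$ are linearly independent over $\Q$.
\end{Th}

Since $m\leq s/(2L)$, the value $w=1$ is allowed as soon as $L\geq76\sqrt{s\log s}$. So we may cut $\{3,5,\ldots,s\}$ into about $\frac1{152}\sqrt{s/\log s}$ blocks and require one value from each. This gives as many independent values as~\eqref{eqFischler}, up to a constant factor, and they are evenly spread.

Longer blocks give more values: if $L$ is of order $s^\theta$ with $\frac12<\theta\leq1$, and the blocks fill $[3,s]$, then $mw$ can be of order $s^{(1+\theta)/3}(\log s)^{-2/3}$. For a single block we have a better constant.

\begin{Th}\label{thdim}
If $s$ is odd and large enough, then
$$
\dim_\Q\Span_\Q(1,\zeta(3),\zeta(5),\ldots,\zeta(s))\geq\frac12\Big(\frac{s}{\log s}\Big)^{2/3}.
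$$
\end{Th}

With slightly longer intervals, infinitely many of them can be prescribed at once.

\begin{Th}\label{thinfinite}
For any $\eps>0$ there exists $x_0$ with the following property. Let $x_1,x_2,\ldots\geq x_0$ be such that the intervals $[x_i,\,x_i+\sqrt{x_i}(\log x_i)^{1+\eps}]$ are pairwise disjoint. Then one can choose an odd integer $k_i$ in the $i$-th interval, for every $i$, so that $1,\zeta(k_1),\zeta(k_2),\ldots$ are linearly independent over $\Q$.
\end{Th}

The choices in Theorems~\ref{thblocks} and~\ref{thinfinite} are not made one block at a time. Indeed, for a single block with about $\sqrt{s\log s}$ elements our lower bound on the dimension is only a constant, so that earlier choices might exhaust it. What we need is a lower bound for every union of blocks, and this is our main Diophantine result.

\begin{Th}\label{thunion}
Let $s\geq3$ be an integer, and let $\calS\subset[3,s]$ be a union of $g\geq1$ pairwise disjoint blocks. Put $M=\Card\calS$ and $L=M/g$. If $ML^3\geq800\,s^2\log s$, then
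$$
d(\calS)\geq\frac1{200}\min\left(\frac{ML}{s\log s},\ \Big(\frac{M^2L}{s\log^2s}\Big)^{1/3}\right).
$$
\end{Th}

For instance, if $M$ is of order $s$ and $L$ is of order $s^\theta$ with $\frac13<\theta\leq\frac12$, then $d(\calS)\gg s^\theta/\log s$.

These results fall short of the conjecture. In particular we do not obtain a positive proportion of independent values, nor any exponent larger than $2/3$ (see Remark~\ref{remlimit}).

\bigskip

To prove~\eqref{eqFischler}, Fischler constructs small linear forms with Siegel's lemma, and then applies a linear independence criterion. We keep one of his key observations: derivatives of order up to $s$ of an integer-valued polynomial of degree $\nu$ have denominators of size about $s^\nu$, not $e^{s\nu}$. We replace Siegel's lemma and the criterion with a single interpolation determinant, in the sense of Laurent~\cite{Laurent}. Determinants, of Hankel type, are also the main tool in~\cite{Fauzan,FLSZ,Davidson}.

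Our auxiliary functions are
$$
F_j(x)=P_j(x)+\sum_{i\in\calI}\sum_{b=1}^BA_{i,b}(x)\sum_{t\in\frac1b\Z,\ |t|>3n}\frac{\sgn t}{(x-t)^{i+j}}\qquad(j\in\calJ),
$$
with unknown polynomials $A_{i,b}$ and $P_j$. Their first Taylor coefficients at the points of $\frac12\Z\cap[-n,n]$ lie in a $\Q$-vector space of dimension $d(\calS)$, so prescribing one of them costs only $d(\calS)$ equations.

The parameter $b$ provides more unknowns without bringing in new numbers, and it is the source of the exponent $2/3$. The use of sums over $\frac1b\Z$ for several $b$ comes from~\cite{Zudilintrick,Sprang,FSZ}, where it serves to eliminate zeta values. The parameter $j$ is what makes short blocks accessible. To keep denominators small we have to impose many linear equations on the $A_{i,b}$, but these equations are common to all the $F_j$, and each $F_j$ makes the determinant smaller.

\bigskip

Section~\ref{sectools} collects two lemmas on divided differences and recalls Rado's theorem. In \S\ref{secinterp} we solve an interpolation problem by functions $F_j$; this provides a non-zero determinant. We estimate this determinant and deduce Theorems~\ref{thblocks} to~\ref{thunion} in \S\ref{secmain}.

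\section{Diophantine tools}\label{sectools}

Throughout the paper we write $\tau_{y,u}(f)=f^{(u)}(y)/u!$. The polynomial part of a rational function $f$ is denoted by $[f]_+$, and $\sgn0=0$.

\subsection{Denominators of divided differences}

Let $f$ be holomorphic on a neighborhood of the disk $|x|\leq R$, and let $x_0,\ldots,x_r$ be points of the open disk, not necessarily distinct. The divided difference of order $r$ is
\begin{equation}\label{eqdd}
f[x_0,\ldots,x_r]=\frac1{2\pi\sqrt{-1}}\int_{|x|=R}\frac{f(x)\,{\rm d}x}{(x-x_0)\cdots(x-x_r)}.
\end{equation}
It equals $\tau_{y,r}(f)$ when all nodes are equal to $y$. More generally, for a polynomial $f$ we have
\begin{equation}\label{eqquot}
\tau_{y,u}\Big(\Big[\frac{f(x)}{(x-t)^k}\Big]_+\Big)=f[\underbrace{t,\ldots,t}_{k},\underbrace{y,\ldots,y}_{u+1}].
\end{equation}

For $s\geq1$ and $\nu\geq0$ we let
$$
\Delta_{s,\nu}=\prod_{i=1}^s\lcm(1,2,\ldots,\lfloor\nu/i\rfloor),
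$$
where an empty lcm is $1$. This is the integer that appears in~\cite[Lemma 2]{Fischler}. Its $p$-adic valuation is $\sum_{e\geq1}\min(s,\lfloor\nu/p^e\rfloor)$. For fixed $s$, the prime number theorem gives
\begin{equation}\label{eqDelta}
\log\Delta_{s,\nu}=\nu\sum_{i=1}^s\frac1i+o(\nu)\leq\nu(\log s+1)+o(\nu)\quad\mbox{as }\nu\to\infty.
\end{equation}
The next lemma is in the spirit of Carlitz's work~\cite{Carlitz} on integer-valued polynomials.

\begin{Lem}\label{lemden}
All divided differences of order $r\leq s$ of the polynomial $\Delta_{s,\nu}\binom x\nu$, at integer nodes, are integers.
\end{Lem}

\begin{proof}
We may assume $r\leq\nu$. Apply Leibniz' rule
$$
(f_1f_2)[x_0,\ldots,x_r]=\sum_{\mu=0}^rf_1[x_0,\ldots,x_\mu]\,f_2[x_\mu,\ldots,x_r]
$$
repeatedly to the product $x(x-1)\cdots(x-\nu+1)$. We get a sum indexed by the ways of deleting $r$ factors. The remaining factors form $r+1$ consecutive strings, of lengths $\nu_0,\ldots,\nu_r\geq0$ with $\sum_\mu\nu_\mu=\nu-r$, and the $\mu$-th string is evaluated at $x_\mu$. The corresponding term is therefore a multiple of $\nu_0!\cdots\nu_r!$.

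It remains to see that $\nu!$ divides $\Delta_{s,\nu}\,\nu_0!\cdots\nu_r!$. For any prime power $q$ we have
$$
\nu+1=\sum_{\mu=0}^r(\nu_\mu+1)\leq q\sum_{\mu=0}^r\big(\lfloor\nu_\mu/q\rfloor+1\big),
$$
so that $\lfloor\nu/q\rfloor-\sum_\mu\lfloor\nu_\mu/q\rfloor\leq\min(r,\lfloor\nu/q\rfloor)$. Summing over the powers of a prime completes the proof.
\end{proof}

\subsection{An analytic estimate}

Given positive integers $h$ and $n$, we let
\begin{equation}\label{eqY}
Y=\tfrac12\Z\cap[-n,n],\qquad N=h\Card Y=h(4n+1),\qquad R=3n.
\end{equation}

\begin{Lem}\label{lemana}
Let $n$ be large enough in terms of $h$. There exist linear forms $\widetilde\tau_0,\ldots,\widetilde\tau_{N-1}$, obtained from the $N$ forms $\tau_{y,u}$ $(y\in Y$, $0\leq u<h)$ by a real matrix of determinant $\pm1$, and positive numbers $\eta_0,\ldots,\eta_{N-1}$, such that
$$
|\widetilde\tau_\mu(f)|\leq\eta_\mu\max_{|x|=R}|f(x)|
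$$
for any $f$ holomorphic on a neighborhood of $|x|\leq R$, and
$$
\sum_{\mu=0}^{N-1}\log\eta_\mu\leq-1.89\,\frac{N^2}2 .
$$
\end{Lem}

\begin{proof}
Let $x_0,\ldots,x_{N-1}$ be the points $0,\frac12,-\frac12,1,-1,\ldots,n,-n$ in this order, each repeated $h$ times in a row. Then $|x_\mu|=n\mu/N+O(1)$. Put
$$
v_\mu=\prod_{\mu'<\mu,\ x_{\mu'}\neq x_\mu}(x_\mu-x_{\mu'}),\qquad\widetilde\tau_\mu(f)=v_\mu\,f[x_0,\ldots,x_\mu].
$$
Order the $\tau_{y,u}$ in the same way, with $u$ increasing for each $y$. The residue theorem applied to~\eqref{eqdd} shows that the $\widetilde\tau_\mu$ are obtained from them by a triangular matrix with $1$'s on the diagonal. We have
$$
\sum_\mu\log|v_\mu|=h^2\sum_{l=1}^{4n}(4n+1-l)\log\frac l2=\frac{N^2}2\Big(\log(2n)-\frac32\Big)+o(n^2).
$$

Let $|x|=R$ and $y\in Y$. Then $|x-y|\,|x+y|\geq R^2-y^2$ and $|x-y|\geq\frac23\sqrt{R^2-y^2}$. All non-zero nodes among $x_0,\ldots,x_\mu$, except at most $h$, can be grouped in opposite pairs. By~\eqref{eqdd} we may therefore take
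$$
\eta_\mu=(3/2)^hR\,|v_\mu|\prod_{\mu'\leq\mu}(R^2-x_{\mu'}^2)^{-1/2}.
$$
Now $\frac12\log(R^2-y^2)\geq\log(3n)-y^2/(16n^2)$ for $|y|\leq n$, and $\int_0^1(1-z)z^2\,{\rm d}z=\frac1{12}$. Hence
$$
\sum_{\mu'=0}^{N-1}(N-\mu')\,\tfrac12\log(R^2-x_{\mu'}^2)\geq\frac{N^2}2\Big(\log(3n)-\frac1{96}\Big)+o(n^2).
$$
The lemma follows since $\log\frac32+\frac32-\frac1{96}=1.895\ldots$
\end{proof}

\subsection{Independent transversals}

We shall use Rado's theorem~\cite{Rado} in the following form.

\begin{Lem}\label{lemrado}
Let $(X_i)$ be a finite or countable family of finite subsets of a vector space. Assume that for every $g\geq1$, the union of any $g$ members of the family spans a subspace of dimension at least $g$. Then there is a linearly independent family $(\xi_i)$ with $\xi_i\in X_i$ for every $i$.
\end{Lem}

The finite case is the one in~\cite{Rado}. The countable case follows from it by K\"onig's lemma, because the sets $X_i$ are finite.

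\section{Non-explicit interpolating functions}\label{secinterp}

In this section we define the functions $F_j$, and prove that they can be given arbitrary rational Taylor coefficients with polynomials of controlled degree. The result is Proposition~\ref{propinterp}; it is stated in \S\ref{subsecoutput} and proved in \S\ref{subsecproof}.

\subsection{Setting and statement}\label{subsecoutput}

We fix positive integers $h$ and $B$, a non-empty finite set $\calI$ of integers $i\geq2$, and a non-empty finite set $\calJ$ of integers $j\geq0$. We let
$$
j_0=\max\calJ,\qquad a=\max\calI+j_0,\qquad\beta=\Card\calJ,\qquad\rho=B\Card\calI+\beta .
$$
We also fix a finite set $\calS$ of odd integers $k\geq3$ such that
\begin{equation}\label{eqS}
\mbox{$\calS$ contains all odd integers $i+j+u$ with $i\in\calI$, $j\in\calJ$ and $0\leq u<h$.}
\end{equation}
Let $V$ be the $\Q$-vector space spanned by $1$ and the $\zeta(k)$ with $k\in\calS$, and let $d=d(\calS)$ be its dimension. The integer $n\geq1$ will tend to infinity while all these data stay fixed, and $Y$, $N$, $R$ are given by~\eqref{eqY}.

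For $k\geq2$ and $1\leq b\leq B$ we put $T_b=\frac1b\Z\cap[-R,R]$ and
$$
Z_{k,b}(x)=\sum_{t\in\frac1b\Z,\ |t|>R}\frac{\sgn t}{(x-t)^k}.
$$
This function is holomorphic on a neighborhood of the disk $|x|\leq R$, and on this disk
\begin{equation}\label{eqZbound}
|Z_{k,b}(x)|\leq2b^k\zeta(k).
\end{equation}
For $y\in Y$ we have
\begin{equation}\label{eqZLambda}
Z_{k,b}(x)=\Lambda_{k,b,y}(x)-\sum_{t\in T_b}\frac{\sgn(t-y)}{(x-t)^k},\quad\mbox{where}\quad\Lambda_{k,b,y}(x)=\sum_{t\in\frac1b\Z}\frac{\sgn(t-y)}{(x-t)^k}.
\end{equation}
The function $\Lambda_{k,b,y}$ is holomorphic at $y$, with
\begin{equation}\label{eqLambda}
\tau_{y,u}(\Lambda_{k,b,y})=(-1)^k\binom{k+u-1}{u}\sum_{t\in\frac1b\Z,\ t\neq y}\frac{\sgn(t-y)}{(t-y)^{k+u}} .
\end{equation}
Here $b(t-y)$ ranges over $\Z\setminus\{0\}$ or over $\Z+\frac12$. So the last sum is zero if $k+u$ is even. If $k+u$ is odd, it equals $2b^{k+u}\zeta(k+u)$ or $2b^{k+u}(2^{k+u}-1)\zeta(k+u)$ respectively.

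We write the elements of $\Q(x)^\rho$ as $e=(A,P)$, with $A=(A_{i,b})_{i\in\calI,\,1\leq b\leq B}$ and $P=(P_j)_{j\in\calJ}$. We let
$$
F_j(e)=P_j+\sum_{i\in\calI}\sum_{b=1}^BA_{i,b}\,Z_{i+j,b}\qquad(j\in\calJ).
$$
For $e\in\Q[x]^\rho$, we denote by $\deg e$ the largest degree of its coordinates. For such an $e$, Eqns.~\eqref{eqS}, \eqref{eqZLambda} and~\eqref{eqLambda} show that
\begin{equation}\label{eqinV}
\tau_{y,u}(F_j(e))\in V\quad\mbox{for any }j\in\calJ,\ y\in Y,\ 0\leq u<h.
\end{equation}

The rational functions in~\eqref{eqZLambda} would give these numbers large denominators. To avoid this, we call $e\in\Q[x]^\rho$ \emph{admissible} if
\begin{equation}\label{eqadm}
\sum_{i\in\calI}\frac{A_{i,b}(x)}{(x-t)^{i+j_0}}\ \mbox{ is a polynomial, for any $1\leq b\leq B$ and any $t\in T_b$.}
\end{equation}
This amounts to $a$ linear equations for each pair $(b,t)$. It implies the same property with any $j\in\calJ$ in place of $j_0$. Counting also $d$ equations for each number~\eqref{eqinV}, we arrive at the total
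\begin{equation}\label{eqGamma}
\Gamma=d\beta N+a\sum_{b=1}^B(6bn+1).
\end{equation}

\begin{Prop}\label{propinterp}
There is a constant $c_1\geq0$, independent of $n$, with the following property. For any rational numbers $r_{j,y,u}$ $(j\in\calJ$, $y\in Y$, $0\leq u<h)$ there exists an admissible $e\in\Q[x]^\rho$ such that $\deg e<\Gamma/\rho+c_1$ and
$$
\tau_{y,u}(F_j(e))=r_{j,y,u}\quad\mbox{for any }j,y,u .
$$
\end{Prop}

We do not claim that the $\Gamma$ equations are independent. This is why no information is needed on the possible relations between zeta values.

\subsection{Proof of Proposition~\ref{propinterp}}\label{subsecproof}

The argument follows the idea of Shidlovsky's lemma~\cite[Chapter 3]{Shidlovsky}, with the shift $x\mapsto x+1$ instead of differentiation. Difference equations are used for a similar purpose in~\cite[\S5]{FLSZ} and~\cite[\S2.5]{Davidson}.

Let $\calM$ be the set of admissible $e$ such that every $F_j(e)$ vanishes to order at least $h$ at every point of $Y$. It is a $\Q[x]$-submodule of $\Q[x]^\rho$. By~\eqref{eqinV}, its codimension over $\Q$ is at most $\Gamma$.

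\bigskip

\noindent{\bf Step 1:} Shifting the elements of $\calM$.

The difference $C_{k,b}(x)=Z_{k,b}(x+1)-Z_{k,b}(x)$ is a rational function, namely
\begin{equation}\label{eqC}
C_{k,b}(x)=\sum_{t\in\Omega_b}\frac1{(x-t)^k},\quad\mbox{where}\quad\Omega_b=\tfrac1b\Z\cap\big([-R-1,-R)\cup(R-1,R]\big).
\end{equation}
For $e=(A,P)\in\Q(x)^\rho$, let $\sigma(e)$ be the vector with coordinates
$$
A_{i,b}(x+1)\quad\mbox{and}\quad P_j(x+1)+\sum_{i,b}A_{i,b}(x+1)\,C_{i+j,b}(x).
$$
The map $\sigma$ is additive. It satisfies $\sigma(fe)=f(x+1)\sigma(e)$ for $f\in\Q(x)$, and $F_j(\sigma(e))(x)=F_j(e)(x+1)$. Consider the polynomial
$$
\Pi(x)=(x-n)^h\,(x-n+\tfrac12)^h\prod_{t\in\Omega_1\cup\cdots\cup\Omega_B}(x-t)^a .
$$
Its degree $c$ does not depend on $n$. We claim that
\begin{equation}\label{eqshift}
e\in\calM\quad\Longrightarrow\quad\Pi\,\sigma(e)\in\calM\ \mbox{ and }\ \deg(\Pi\,\sigma(e))\leq\deg e+c .
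\end{equation}
Indeed, Eq.~\eqref{eqC} shows that $\Pi\sigma(e)$ has polynomial coordinates of degree at most $\deg e+c$. Condition~\eqref{eqadm} holds for $\Pi\sigma(e)$ at $t\leq R-1$ because it holds for $e$ at $t+1$. It holds at $t>R-1$ because $(x-t)^a$ divides $\Pi$. In the same way, $\Pi(x)F_j(e)(x+1)$ vanishes to order at least $h$ at the points $y\leq n-1$ of $Y$, because $y+1\in Y$. It does so at $n-\frac12$ and $n$ because of the factor $\Pi$, since $n+1\leq R$.

\bigskip

\noindent{\bf Step 2:} A stable subspace.

For an integer $\delta$, let $W_\delta$ be the $\Q(x)$-vector space spanned by the elements of $\calM$ of degree at most $\delta$. Let $\delta_0=\lfloor\Gamma/\rho\rfloor$. Since $\rho(\delta_0+1)>\Gamma$, we have $W_{\delta_0}\neq\{0\}$. Two consecutive terms of the chain
$$
W_{\delta_0}\subset W_{\delta_0+c}\subset\cdots\subset W_{\delta_0+\rho c}\subset\Q(x)^\rho
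$$
with indices at most $\delta_0+\rho c$ are therefore equal. We obtain $\delta\leq\Gamma/\rho+\rho c$ such that $W=W_\delta$ is non-zero and equal to $W_{\delta+c}$. By~\eqref{eqshift} we have $\sigma(W)\subset W$.

\bigskip

\noindent{\bf Step 3:} Comparison of $W$ with $E_0=\{(A,P)\in\Q(x)^\rho,\ A=0\}$.

We prove that $W\subset E_0$ or $E_0\subset W$. We shall use the fact that a subspace of $\Q(x)^l$ which is stable under $x\mapsto x+1$ has a basis in $\Q^l$. Indeed its reduced echelon basis is unique, so the entries of this basis are periodic rational functions, hence constants.

Assume that neither inclusion holds. The projection of $W$ on the coordinates $A$ is non-zero and stable under the shift. So $W$ contains a vector $e=(\alpha,P)$ where $\alpha=(\alpha_{i,b})$ is constant and non-zero. The space $W\cap E_0$ is a proper subspace of $E_0$, also stable under the shift. So it lies in the kernel of a non-zero linear form on $E_0$ with rational coefficients $\lambda_j$, $j\in\calJ$. Since $\sigma(e)-e\in W\cap E_0$, we get
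\begin{equation}\label{eqtelescope}
\sum_{j,i,b}\lambda_j\alpha_{i,b}\,C_{i+j,b}(x)=G(x)-G(x+1),\quad\mbox{with }G=\sum_j\lambda_jP_j\in\Q(x).
\end{equation}

Let $b_1$ be the largest $b$ for which some $\alpha_{i,b}$ is non-zero. Let $i_1$ be the largest $i$ with $\alpha_{i,b_1}\neq0$, and $j_1$ the largest $j$ with $\lambda_j\neq0$. In the partial fraction expansion of each side of~\eqref{eqtelescope}, add up the coefficients of $(x-t)^{-i_1-j_1}$ over all $t\in\frac1{b_1}+\Z$. On the right we find $0$. On the left, the class $\frac1{b_1}+\Z$ does not meet $\Omega_b$ if $b<b_1$, and it meets $\Omega_{b_1}$ in two points. So we find $2\lambda_{j_1}\alpha_{i_1,b_1}\neq0$, which is a contradiction.

\bigskip

\noindent{\bf Step 4:} Reducing the degree.

By Hermite interpolation there is $e_0=(0,P)\in\Q[x]^\rho$ with $\deg e_0<N$ and $\tau_{y,u}(P_j)=r_{j,y,u}$ for all $j,y,u$. This vector is admissible.

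If $W\subset E_0$, then some non-zero polynomial of degree at most $\delta$ vanishes to order $h$ on $Y$. Hence $N\leq\delta$, and we take $e=e_0$.

Otherwise $e_0\in W$ by Step 3. We write $e_0=\sum_{l\geq1}f_le_l$, a finite sum with $f_l\in\Q(x)$, $e_l\in\calM$ and $\deg e_l\leq\delta$. Then we let
$$
e=e_0-\sum_{l\geq1}[f_l]_+\,e_l=\sum_{l\geq1}\big(f_l-[f_l]_+\big)e_l .
$$
The first expression shows that $e$ is admissible and gives the required Taylor coefficients. The second one shows that $\deg e<\delta$.

In both cases Proposition~\ref{propinterp} holds with $c_1=\rho c$. \qed

\section{Main part of the proof}\label{secmain}

All our theorems come from one inequality, which is stated in \S\ref{subsecineq} and proved in \S\S\ref{subsecforms} and~\ref{subsecdet}. We choose the parameters in \S\ref{subsecparam} to obtain Theorems~\ref{thdim} and~\ref{thunion}. Theorems~\ref{thblocks} and~\ref{thinfinite} are deduced in \S\ref{subsecend}.

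\subsection{The main inequality}\label{subsecineq}

We keep the notation of \S\ref{subsecoutput}, including assumption~\eqref{eqS}.

\begin{Prop}\label{propmain}
For any integer $s\geq a+h-1$ we have
\begin{equation}\label{eqmain}
d(\calS)\geq\sqrt{\frac{1.89\,B\Card\calI}{\beta\,(\log s+8)}}-\frac{3aB(B+1)}{4\beta h}.
\end{equation}
\end{Prop}

In the proof we may assume $\beta\leq B\Card\calI$, since otherwise the right-hand side is less than $1$. Implied constants in \S\S\ref{subsecforms} and~\ref{subsecdet} may depend on everything except $n$. We let $D=\lceil\Gamma/\rho+c_1\rceil$. Since $\rho\leq2Ba$ and $\Gamma\geq3aB^2n$, we have
\begin{equation}\label{eqD}
D=\Gamma/\rho+O(1)\quad\mbox{and}\quad D\geq\tfrac32Bn .
\end{equation}

\subsection{Linear forms with integer coefficients}\label{subsecforms}

Let $\calE$ be the $\Q$-vector space of all $e\in\Q[x]^\rho$ with $\deg e<D$. Put
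$$
f_{\nu,b}(x)=\Delta_{s,\nu}\binom{2bx}{\nu}\qquad(0\leq\nu<D).
$$
We use the basis of $\calE$ made of the following vectors with a single non-zero coordinate: either $A_{i,b}=f_{\nu,b}$, or $P_j=f_{\nu,1}$. To such a basis vector we attach the weight
$$
\omega(e)=2^{5D}\Delta_{s,\nu}.
$$
If $l$ is an integer and $|z|\leq l$, then $|\binom z\nu|\leq2^{l+\nu}$. Moreover $2B(R+1)\leq4D+2B$ by~\eqref{eqD}. So the non-zero coordinate of a basis vector $e$ is $O(\omega(e))$ on the disk $|x|\leq R+1$. Using~\eqref{eqZbound} we deduce that
\begin{equation}\label{eqFbound}
\max_{|x|=R}|F_j(e)(x)|=O(\omega(e)).
\end{equation}
Lemma~\ref{lemden}, and Eq.~\eqref{eqdd} on the circle of radius $R+1$, give also the following property.
\begin{itemize}
\item[$(*)$] The divided differences of $f_{\nu,b}$ of order at most $s$, at nodes in $\frac1{2b}\Z\cap[-R,R]$, are integers of absolute value $O(n\,2^{5D}\Delta_{s,\nu})$.
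\end{itemize}

We now define two families of linear forms on $\calE$. For $1\leq b\leq B$, $t\in T_b$ and $1\leq k\leq a$, let $p_{b,t,k}(e)$ be the coefficient of $(x-t)^{-k}$ in the Laurent expansion at $t$ of the sum in~\eqref{eqadm}. A vector $e$ is admissible if, and only if, all these forms vanish at $e$.

For $j\in\calJ$, $y\in Y$ and $0\leq u<h$, let
$$
\calL_{j,y,u}(e)=\tau_{y,u}\left(P_j+\sum_{i,b}\Big(A_{i,b}\,\Lambda_{i+j,b,y}-\sum_{t\in T_b}\sgn(t-y)\Big[\frac{A_{i,b}(x)}{(x-t)^{i+j}}\Big]_+\Big)\right).
$$
By~\eqref{eqZLambda} and~\eqref{eqadm},
\begin{equation}\label{eqLF}
\calL_{j,y,u}(e)=\tau_{y,u}(F_j(e))\quad\mbox{if $e$ is admissible.}
\end{equation}
For any $e\in\calE$ we have $\calL_{j,y,u}(e)\in V$. Choose a basis $\xi_1=1,\xi_2,\ldots,\xi_d$ of $V$, independent of $n$. Let $q$ be a common denominator of the coordinates of the numbers $\zeta(k)$, $k\in\calS$, in this basis. We define linear forms $\calL^{(l)}_{j,y,u}:\calE\to\Q$ by
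$$
q\,\calL_{j,y,u}(e)=\sum_{l=1}^d\calL^{(l)}_{j,y,u}(e)\,\xi_l .
$$

\begin{Lem}\label{lemcoeffs}
At any basis vector $e$, the $\Gamma$ forms $p_{b,t,k}$ and $\calL^{(l)}_{j,y,u}$ take integer values of absolute value $O(n^2\omega(e))$.
\end{Lem}

\begin{proof}
Let $f$ be the non-zero coordinate of $e$. Each $p_{b,t,k}(e)$ is zero, or is a Taylor coefficient of $f=f_{\nu,b}$ at $t$ of order less than $a$. So $(*)$ applies to it.

By~\eqref{eqLambda} and~\eqref{eqS}, the Taylor coefficients of $\Lambda_{i+j,b,y}$ at $y$ of order less than $h$ are zero or bounded integer multiples of numbers $\zeta(k)$ with $k\in\calS$. In $\calL_{j,y,u}(e)$ they are multiplied by Taylor coefficients of $f$ at $y$, of order less than $h$. There are $O(n)$ other terms. By~\eqref{eqquot}, each of them is, up to sign, a divided difference of $f$ of order at most $a+h-1\leq s$, at nodes allowed in $(*)$. The lemma follows.
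\end{proof}

\subsection{The determinant}\label{subsecdet}

Consider all forms $p_{b,t,k}$, and all forms $\calL^{(l)}_{j,y,u}$ with $l\geq2$. Extract from them a maximal linearly independent family $\calU$, and let $K\subset\calE$ be its kernel. By~\eqref{eqLF}, $K$ consists of the admissible $e\in\calE$ for which all the numbers~\eqref{eqinV} are rational, and
\begin{equation}\label{eqonK}
\calL^{(1)}_{j,y,u}(e)=q\,\tau_{y,u}(F_j(e))\quad\mbox{for any }e\in K.
\end{equation}

Proposition~\ref{propinterp} shows that the $\beta N$ forms $\calL^{(1)}_{j,y,u}$ are linearly independent on $K$. Together with $\calU$ they make up $r$ linearly independent forms on $\calE$, with $r\leq\Gamma$. We can therefore choose $r$ basis vectors $e_1,\ldots,e_r$ such that the matrix of values of these forms (rows) at these vectors (columns) has a non-zero determinant $\calD$. By Lemma~\ref{lemcoeffs}, $\calD$ is an integer, so that $|\calD|\geq1$.

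We now bound $|\calD|$ from above. By~\eqref{eqonK}, the difference between $\calL^{(1)}_{j,y,u}$ and the real-valued form $e\mapsto q\,\tau_{y,u}(F_j(e))$ vanishes on $K$. Since the forms in $\calU$ are rational, this difference is a real linear combination of them. So we may replace each row $\calL^{(1)}_{j,y,u}$ with $q\,\tau_{y,u}(F_j(\cdot))$ without changing $\calD$.

Next, for each $j\in\calJ$ we replace these $N$ rows with the rows $q\,\widetilde\tau_\mu(F_j(\cdot))$ of Lemma~\ref{lemana}. This does not change $|\calD|$. By~\eqref{eqFbound}, the entry of such a row in the column $e_l$ is $O(\eta_\mu\,\omega(e_l))$. The entries of the rows of $\calU$ are $O(n^2\omega(e_l))$. Expanding the determinant, and using $r=O(n)$, we obtain
\begin{equation}\label{eqdet}
0\leq\log|\calD|\leq\sum_{l=1}^r\log\omega(e_l)-1.89\,\frac{\beta N^2}2+O(n\log n).
\end{equation}

Each degree $\nu<D$ occurs for exactly $\rho$ basis vectors. So~\eqref{eqDelta} and~\eqref{eqD} yield
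$$
\sum_{l=1}^r\log\omega(e_l)\leq5\Gamma D\log2+\rho\sum_{\nu<D}\log\Delta_{s,\nu}\leq\frac{\Gamma^2}{2\rho}\big(10\log2+\log s+1\big)+o(n^2).
$$
Since $10\log2<7$ and $\rho\geq B\Card\calI$, Eq.~\eqref{eqdet} implies
$$
\lim_{n\to\infty}\frac{\Gamma}{\beta N}\geq\sqrt{\frac{1.89\,B\Card\calI}{\beta(\log s+8)}} .
$$
By~\eqref{eqGamma} this limit equals $d+\frac{3aB(B+1)}{4\beta h}$. Proposition~\ref{propmain} is proved. \qed

\subsection{Choice of parameters: proof of Theorems~\ref{thdim} and~\ref{thunion}}\label{subsecparam}

\begin{proof}[Proof of Theorem~\ref{thdim}]
Let $s\geq3$ be odd. We take $\calS=\{3,5,\ldots,s\}$, $a=h=\frac{s+1}2$, $\calI=\{2,\ldots,a\}$ and $\calJ=\{0\}$. For any $B\geq1$, Proposition~\ref{propmain} gives
\begin{equation}\label{eqexplicit}
d(\calS)\geq\sqrt{\frac{0.945\,B(s-1)}{\log s+8}}-\frac34B(B+1).
\end{equation}
With $B=\lfloor0.47\,(s/\log s)^{1/3}\rfloor$, the right-hand side is $(\gamma+o(1))(s/\log s)^{2/3}$ as $s\to\infty$, where
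$$
\gamma=\sqrt{0.945\cdot0.47}-\tfrac34\cdot0.47^2=0.5007\ldots>\tfrac12 .
$$
This proves Theorem~\ref{thdim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thunion}]
Let $h=\lceil L/2\rceil$. Let $\calI$ be the set of all $k$ such that $k,k+2,\ldots,k+2h-2$ belong to $\calS$. Each block has at most $h-1$ elements outside $\calI$, so that
$$
\Card\calI\geq M-g(h-1)\geq M/2 .
$$
We take $\calJ=\{0,\ldots,\beta-1\}$, where $1\leq\beta\leq h$ is chosen below. Then~\eqref{eqS} holds and $a+h-1\leq s$. As $\log s+8\leq9\log s$, Proposition~\ref{propmain} yields
$$
d(\calS)\geq0.3\sqrt{\frac{BM}{\beta\log s}}-\frac{3sB^2}{\beta L}.
$$
Put $\Theta=ML^2/(400s^2\log s)$. If $B^3\leq\beta\Theta$, the second term is at most half of the first one, and therefore
\begin{equation}\label{eqhalf}
d(\calS)\geq0.15\sqrt{\frac{BM}{\beta\log s}} .
\end{equation}

If $\Theta\geq1$, we take $\beta=1$ and $B=\lfloor\Theta^{1/3}\rfloor\geq\Theta^{1/3}/2$. Then~\eqref{eqhalf} gives
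$$
d(\calS)\geq\frac{0.15}{\sqrt2\cdot400^{1/6}}\Big(\frac{M^2L}{s\log^2s}\Big)^{1/3}.
$$

If $\Theta<1$, we take $B=1$ and $\beta=\lceil1/\Theta\rceil\leq2/\Theta$. The assumption $ML^3\geq800s^2\log s$ means that $1/\Theta\leq L/2$, so we have indeed $\beta\leq h$. Then~\eqref{eqhalf} gives
$$
d(\calS)\geq\frac{0.15}{\sqrt{800}}\cdot\frac{ML}{s\log s}.
$$
Both numerical constants are greater than $1/200$.
\end{proof}

\subsection{End of the proof}\label{subsecend}

We apply Lemma~\ref{lemrado} in the $\Q$-vector space $\R/\Q$. In this space, the numbers $\zeta(k)$ with $k\in\calS$ span a subspace of dimension $d(\calS)-1$.

\begin{proof}[Proof of Theorem~\ref{thblocks}]
Let $\calS$ be the union of $g$ of the blocks, with $1\leq g\leq m$, so that $M=gL$. Since $w\geq1$ we have $L^2\geq400s\log s$, hence $ML^3\geq L^4\geq800s^2\log s$. Theorem~\ref{thunion} gives
$$
d(\calS)\geq\frac g{200}\min\left(\frac{L^2}{s\log s},\ \frac{L}{(gs\log^2s)^{1/3}}\right)\geq2gw,
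$$
and therefore $d(\calS)-1\geq gw$. So Lemma~\ref{lemrado} applies to the family in which the image in $\R/\Q$ of each set $\{\zeta(k),\ k\in\calB_i\}$ is repeated $w$ times. The chosen values are independent, so their arguments are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thinfinite}]
In this proof, implied constants depend only on $\eps$. We take $x_0=2^{l_0}$ with $l_0$ large in terms of $\eps$. We say that the $i$-th interval has level $l$ if $2^l\leq x_i<2^{l+1}$. Such an interval lies in $[3,2^{l+2}]$, and it contains a block with
$$
L_l=\big\lfloor\tfrac13\,2^{l/2}(l\log2)^{1+\eps}\big\rfloor
$$
elements.

Consider $g\geq1$ of the intervals, among which $g_l$ have level $l$. Let $d=d(\calS)$, where $\calS$ is the set of all odd integers they contain. The intervals are disjoint, so $g_lL_l\leq2^{l+2}$ and $g_l\ll2^{l/2}l^{-1}$.

If $g_l\geq1$, Theorem~\ref{thunion} applies to the $g_l$ blocks of level $l$, with $s=2^{l+2}$, $L=L_l$ and $M=g_lL_l$. According to which term realizes the minimum, it gives
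$$
g_l\ll d\,l^{-1-2\eps}\qquad\mbox{or}\qquad g_l\ll d^{3/2}\,2^{-l/4}\,l^{-1/2}.
$$
Letting $z_l=2^{l/2}/d$, we have in all cases
$$
g_l\ll d\,\Big(l^{-1-2\eps}+l^{-1/2}\min\big(z_l,\,z_l^{-1/2}\big)\Big).
$$
The sequence $(z_l)$ is geometric with ratio $\sqrt2$, so $\sum_l\min(z_l,z_l^{-1/2})$ is bounded by an absolute constant. Summing over $l\geq l_0$, we get $g\ll d\,(l_0^{-2\eps}+l_0^{-1/2})$. If $l_0$ is large enough this implies $d\geq2g$, hence $d-1\geq g$. Lemma~\ref{lemrado} concludes the proof.
\end{proof}

\begin{Remark}
Inequality~\eqref{eqexplicit} holds for every odd $s\geq3$, so Theorem~\ref{thdim} is effective. For example, taking $B=2$ shows that $1,\zeta(3),\ldots,\zeta(1001)$ span a space of dimension at least $7$.
\end{Remark}

\begin{Remark}\label{remlimit}
No other choice of parameters in Proposition~\ref{propmain} improves the order of magnitude in Theorem~\ref{thdim}. Indeed $\Card\calI\leq a$, so the right-hand side of~\eqref{eqmain} is positive only if $B^3\ll\beta h^2/(a\log s)$. It is then $O\big((ah)^{1/3}(\log s)^{-2/3}\big)$, and $a,h\leq s$.
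\end{Remark}

\end{document}
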